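\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{\operatorname{\mathbb E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Pois}{\operatorname{Pois}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[The CLT for Epstein zeta functions on the critical line]
{The Central Limit Theorem for the Epstein zeta function of a random lattice on the critical line}
\author{Claude}
\date{Autonomous unpublished manuscript}

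\begin{abstract}
We find the limit distribution of the Epstein zeta function of a random lattice of large dimension, on and near the critical line. The central value is asymptotically Gaussian, which answers a question of S\"odergren and of Str\"ombergsson and S\"odergren. More generally, the zeta function converges after rescaling to an explicit Gaussian analytic function, with no restriction on the height in terms of the dimension. This also gives the local statistics of the zeros. The proof compares the lengths of the lattice vectors with a Poisson point process, in balls of arbitrarily large volume.
\end{abstract}

\maketitle

\section{Introduction}

Let $L\subset \R^n$ be a lattice of covolume one, with dual lattice $L^*$, and let
\[
E_n(L,s)=\sum_{0\neq v\in L}|v|^{-2s},\qquad \re s>\frac n2,
\]
be its Epstein zeta function. Up to scaling, this is the spectral zeta function of the flat torus $\R^n/L^*$. It continues to the whole plane apart from a simple pole at $s=n/2$, and a functional equation relates it to $E_n(L^*,n/2-s)$, so that the critical line is $\re s=n/4$. We pick $L$ at random from the invariant probability measure on $\mathrm{SL}_n(\R)/\mathrm{SL}_n(\Z)$ and let $n\to\infty$. With $\omega_n$ the volume of the unit ball, a convenient normalization is
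\[
Z_L(\delta):=\frac12\left(\frac{\omega_n}{2}\right)^{-\frac12-\delta}E_n\left(L,\frac n4+\frac{n\delta}{2}\right).
\]
The critical strip is now $|\re\delta|<1/2$, and the critical line is $\re \delta=0$.

The study of this random function was begun by Sarnak and Str\"ombergsson \cite{SaS}, at the edge of the strip. S\"odergren \cite{So13} proved that for fixed $0<\delta<1/2$, the distribution of $Z_L(\delta)$ tends to a stable law of index $2/(1+2\delta)$. He left open whether there is a limit distribution at the central point $\delta=0$, or when $\delta\to0$ with $n$. Str\"ombergsson and S\"odergren call this an outstanding question, and give it as the motivation for the papers \cite{SS19, SS22}. The first proves a central limit theorem for the number of lattice points in balls of subexponential volume, which its authors expect to suffice when $\delta\to 0$ slowly enough. The second proves a mean value formula for $L$ and $L^*$ together, and the asymptotic independence of the lengths of their shortest vectors.

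We answer the question, and treat the entire critical line at the same time. For real $\tau$ put
\[
\Lambda_n(\tau):=n\log\left(e\left|\tfrac12+i\tau\right|\right)\geq n\log\frac e2 .
\]

\begin{thm}\label{thm:values}
As $n\to\infty$, the normalized central value
\[
\frac{E_n(L,n/4)}{\sqrt{2(1-\log 2)\,n\,\omega_n}}
\]
converges in distribution to a standard real Gaussian. For any real sequence $t_n$ with $|t_n|\to\infty$,
\[
\frac{E_n(L,n/4+it_n)}{\sqrt{2\,\omega_n\,\Lambda_n(2t_n/n)}}
\]
converges in distribution to a standard complex Gaussian.
\end{thm}

This is a special case of a functional limit theorem. Let $\mathcal D_R=\C$ for $0<R<\infty$, and let $\mathcal D_\infty=\{\re w>0\}$. By a complex Brownian motion we mean $(B_1+iB_2)/\sqrt2$, with $B_1,B_2$ independent standard real Brownian motions.

\begin{thm}\label{thm:main}
Let $\tau_n\in\R$ and $\lambda_n\to\infty$, with $\Lambda_n(\tau_n)/\lambda_n\to R\in(0,\infty]$. Assume that either
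\[
\text{\rm (a) } \tau_n=0 \text{ for all } n,\qquad\text{or}\qquad \text{\rm (b) } \lambda_n|\tau_n|\to\infty .
\]
Then
\[
F_n(w):=\frac1{\sqrt{\lambda_n}}\,Z_L\left(i\tau_n+\frac w{\lambda_n}\right)
\quad\longrightarrow\quad F(w):=\int_0^R e^{-wy}\,dB(y)
\]
in distribution, for uniform convergence on each compact subset of $\mathcal D_R$. Here $B$ is a real Brownian motion in case {\rm (a)}, and a complex one in case {\rm (b)}.
\end{thm}

Up to passing to subsequences, the theorem covers every sequence $\delta_n$ with $0\leq\re\delta_n\to0$. One takes $\lambda_n=\min(\Lambda_n(\im\delta_n),1/\re\delta_n)$, and if $\lambda_n\im\delta_n$ stays bounded one uses case (a) with complex $w$. Points to the left of the line are reached by the functional equation. For example, if $c_n\to1/4$ and $n(c_n-1/4)\to+\infty$, then $(2c_n-\frac12)^{1/2}\omega_n^{-2c_n}E_n(L,c_nn)$ is asymptotically a standard Gaussian. This agrees with the behaviour of the stable laws of \cite{So13} as $\delta\to0$.

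Theorem~\ref{thm:main} also locates the zeros. Among the zeros $\rho$ of $E_n(L,s)$ with $T<\im\rho\leq 2T$, counted with multiplicity, let $\Pi_{L,T}(I)$ be the proportion for which $2(\re\rho-n/4)\log T\in I$. (If there are no such zeros, set it to be $0$.)

\begin{cor}\label{cor:zeros}
{\rm i)} In the setting of Theorem~\ref{thm:main}, the zeros of $F_n$ converge in distribution, as a point process on $\mathcal D_R$, to the zeros of $F$.

{\rm ii)} For every interval $I\subset\R$,
\[
\lim_{n\to\infty}\limsup_{T\to\infty}\left|\E\Pi_{L,T}(I)-\frac12\int_I\left(\frac1{x^2}-\frac1{\sinh^2x}\right)dx\right|=0 .
\]
\end{cor}

The density in ii) is the one found by Shepp and Vanderbei \cite{SV} for the roots of random polynomials near the unit circle. In case (b) with $R=\infty$, the limit in i) is a conformal image of the determinantal process of Peres and Vir\'ag \cite{PV}.

Our plan is taken from the work of Rudnick and Wigman \cite{RW} on eigenvalue statistics of hyperbolic surfaces of large genus. They write their statistic as a sum over the length spectrum, replace the length spectrum by a Poisson point process inside the characteristic function, and obtain the Gaussian from Campbell's formula, with no recourse to high moments. Avoiding moments matters here: our sums run over exponentially many vectors, and in that range the high moments of lattice point counts are not Gaussian \cite{SS19}.

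In \cite{RW} the replacement is justified by the Poisson limit theorem of Mirzakhani and Petri \cite{MP} and the continuous mapping theorem. Random lattices have a Poisson limit theorem too \cite{So11} (see also \cite{Klartag}), but it concerns the shortest vectors, whose contribution on the critical line is negligible. The main new step is therefore Theorem~\ref{thm:Poisson}, a Poisson approximation with no condition on the volume. To prove it we let the logarithms of the lengths perform independent Brownian motions, which drives them to the Poisson process. The generator of this motion is close to the Laplacian on the space of lattices, and four moments are enough to control the difference. Comparing generators is Barbour's form of Stein's method \cite{Barbour}, and the use of the Laplacian is close to Meckes' work on the approximate normality of eigenfunctions \cite{Meckes}.

As a function of $L$, $E_n(L,n/4+it)$ is a degenerate Eisenstein series. For the modular surface, Hejhal and Rackner \cite{HR} conjectured that Eisenstein series have a Gaussian value distribution as $t\to\infty$. There are results on the second and fourth moments \cite{LS, DK}, and on the second moment in higher rank \cite{Zhang}. Since $t_n$ may grow arbitrarily fast, Theorem~\ref{thm:values} gives the Gaussian law in the iterated limit where first $t\to\infty$ and only then $n\to\infty$. We do not prove it for any fixed $n$.

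\section{Background on random lattices}

\subsection{Generalities}
Throughout, $n$ is large, and implied constants are independent of $n$ and $\tau$. All functions on $\R^n$ are even. We use the measure $d\nu=\frac12dv$, and $\|\cdot\|_p$ is the norm of $L^p(\nu)$. A radial function is regarded as a function of
\[
x=x(v):=\log\left(\tfrac12\omega_n|v|^n\right)\in\R .
\]
In this variable $d\nu=e^xdx$, and a prime denotes $d/dx$.

List the nonzero vectors of $L$ as $\pm v_1,\pm v_2,\dots$, and put $x_j=x(v_j)$. For $g\in L^1(\nu)$ define the centered linear statistic
\[
S(g)=S_L(g):=\sum_j g(v_j)-\int g\,d\nu .
\]
Siegel's mean value theorem says that $\E S(g)=0$, and hence $\E|S(g)|\leq2\|g\|_1$. The lattice $L^*$ has the same distribution as $L$.

We need Rogers' formula \cite{Rogers}, in the form given in \cite[Theorem 1.5 and Remark 2.2]{SS22}. For $k<n$ and Schwartz functions $g_1,\dots,g_k$,
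\begin{equation}\label{Rogers}
\E\prod_{i=1}^k\sum_{v\in L}g_i(v)=\sum_{U}I_U,\qquad
I_U=\int_{(\R^n)^m}\prod_{i=1}^k g_i\Big(\sum_{j=1}^m c_{ji}y_j\Big)\,dy_1\cdots dy_m ,
\end{equation}
with absolute convergence. Here $U$ runs over the linear subspaces of $\Q^k$, $m=\dim U$, the rows of $(c_{ji})$ form a basis of $U\cap\Z^k$, and $I_{\{0\}}=\prod g_i(0)$.

\subsection{Fourier transforms}
The transform $\widehat g(\xi)=\int g(v)e^{-2\pi i v\cdot\xi}dv$ is a unitary involution on even functions, and it commutes with complex conjugation on them. The sharp Hausdorff--Young inequality of Babenko and Beckner \cite{Beckner} gives
\begin{equation}\label{Beckner}
\|\widehat g\|_4\ll\theta^n\|g\|_{4/3},\qquad \theta:=(16/27)^{1/8}.
\end{equation}
Note that $2^{-1/4}<\theta<1$.

Let $e_\delta(x)=e^{-(1/2+\delta)x}$, so that $Z_L(\delta)=\sum_je_\delta(x_j)$ for $\re\delta>1/2$. The function $Z_L$ has residue $1$ at $\delta=1/2$ and grows polynomially in vertical strips. Put
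\[
\gamma(\delta):=\left(2\Gamma(\tfrac n2+1)\right)^{2\delta}\,\frac{\Gamma(\frac n4-\frac{n\delta}2)}{\Gamma(\frac n4+\frac{n\delta}2)} .
\]
The functional equation, and the formula for the Fourier transform of a power of $|v|$ \cite[Chapter IV]{SW}, take the form
\begin{equation}\label{FE}
Z_L(\delta)=\gamma(\delta)Z_{L^*}(-\delta),\qquad \widehat{e_\delta}=\gamma(\delta)e_{-\delta}\qquad(|\re\delta|<\tfrac12).
\end{equation}
We have $|\gamma|=1$ on the imaginary axis. If $\psi(x)=\int\tilde\psi(\eta)e^{-i\eta x}d\eta$ lies in $C_c^\infty(\R)$, then \eqref{FE} gives
\begin{equation}\label{psi star}
\widehat{\psi e_{i\tau}}=\psi^*e_{-i\tau},\qquad
\psi^*(x):=\int_\R\tilde\psi(\eta)\gamma(i\tau+i\eta)e^{i\eta x}d\eta .
\end{equation}
In particular $\psi$ and $\psi^*$ have the same norm in each Sobolev space $H^k=H^k(\R,dx)$.

For $|\re\delta|\leq1/4$, Stirling's formula gives
\[
-\frac{\gamma'}{\gamma}(\delta)=n+\frac n2\log(\tfrac12+\delta)+\frac n2\log(\tfrac12-\delta)+O(\log n).
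\]
Therefore
\begin{equation}\label{Stirling}
\frac{\gamma'}{\gamma}(i\tau+\epsilon)=-\Lambda_n(\tau)+O(n|\epsilon|+\log n),\qquad |\re\epsilon|\leq\tfrac14 .
\end{equation}

We record the direction of a vector $v$ by the matrix
\[
u(v):=\Big(1-\frac1n\Big)^{-1/2}\Big(\frac{vv^{T}}{|v|^2}-\frac1n\,\mathrm{Id}\Big).
\]
It is a unit vector in the space of traceless symmetric matrices, with inner product $\tr(AA')$ and dimension $D=(n-1)(n+2)/2$. Let $u_\alpha$ be its coordinates in an orthonormal basis $A_1,\dots,A_D$. These are spherical harmonics of degree two. On the sphere, $u_\alpha$ has mean zero and $u_\alpha u_\beta$ has mean $\one_{\alpha=\beta}/D$.

By Bochner's relation \cite[Chapter IV]{SW}, for each radial $a\in L^2(\nu)$ there is a radial $a^\dagger$ with
\[
\widehat{au_\alpha}=a^\dagger u_\alpha\quad\text{for all }\alpha .
\]
The map $a\mapsto a^\dagger$ is a linear isometric involution which preserves real functions. Since $\sum|u_\alpha|\geq1$, \eqref{Beckner} implies
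\begin{equation}\label{Beckner2}
\|a^\dagger\|_4\ll n^2\theta^n\|a\|_{4/3}.
\end{equation}
Let $\partial_\alpha$ denote differentiation along the flow $v\mapsto e^{\epsilon A_\alpha}v$. For $|v|=1$ we have $\partial_\alpha x=n\,v^TA_\alpha v$ and $\partial_\alpha^2x=2n(v^TA_\alpha^2v-(v^TA_\alpha v)^2)$, and both derivatives are invariant under scaling. Also $\sum A_\alpha^2=(D/n)\mathrm{Id}$, by rotation invariance. Thus
\begin{equation}\label{derivatives}
\partial_\alpha x=\sqrt{n(n-1)}\,u_\alpha,\qquad \sum_\alpha\partial_\alpha^2x=n(n-1).
\end{equation}
The Fourier transform of $f\circ e^{\epsilon A_\alpha}$ is $\widehat f\circ e^{-\epsilon A_\alpha}$. Differentiating in $\epsilon$ shows that for radial Schwartz $f$,
\begin{equation}\label{dagger derivative}
(f')^\dagger=-(\widehat f\,)' .
\end{equation}

\subsection{The first four cumulants}
For a Poisson process of intensity $\nu$, the joint cumulant $\kappa$ of the linear statistics of $g_1,\dots,g_k$ is $\int g_1\cdots g_k\,d\nu$. For $k\leq4$, a random lattice obeys nearly the same rule, with one more term coming from the dual lattice. Set
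\[
\|g\|_*:=\|g\|_2+\|g\|_4+\|\widehat g\|_4 .
\]
This dominates $\|g\|_p$ and $\|\widehat g\|_p$ for all $2\leq p\leq4$.

\begin{lem}\label{lem:cumulants}
The map $S$ extends continuously from $L^1(\nu)\cap L^2(\nu)$ to $L^2(\nu)$, and for real $g_1,g_2$,
\begin{equation}\label{second}
\E S(g_1)S(g_2)=\int g_1g_2\,d\nu+O\big(2^{-n/2}\|g_1\|_2\|g_2\|_2\big).
\end{equation}
For $k=3,4$ and real $g_i$ with $\|g_i\|_*<\infty$,
\begin{equation}\label{higher}
\kappa\big(S(g_1),\dots,S(g_k)\big)=\int\prod_i g_i\,d\nu+\int\prod_i\widehat g_i\,d\nu+O\Big(\theta^n\prod_i\|g_i\|_*\Big).
\end{equation}
\end{lem}

\begin{proof}
We may assume that the $g_i$ are Schwartz functions. Indeed, multiplying by a wide Gaussian and convolving with a narrow one shows that these are dense for each of the norms $\|\cdot\|_2$, $\|\cdot\|_1+\|\cdot\|_2$ and $\|\cdot\|_*$. The Schwartz case gives $\E S(g)^2\ll\|g\|_2^2$ and $\E S(g)^4\ll\|g\|_*^4$, so we can pass to the limit. We normalize so that $\|g_i\|_2=1$ if $k=2$, and $\|g_i\|_*=1$ otherwise.

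Call $U\subset\Q^k$ \emph{reduced} if neither $U$ nor $U^\perp$ contains a standard basis vector. If the $i$-th basis vector lies in $U^\perp$, then $I_U$ splits off the factor $g_i(0)$. If it lies in $U$, then $I_U$ splits off the factor $\widehat g_i(0)$. Deleting all such coordinates leaves a reduced subspace. Since $\sum_{v\in L}g(v)=2S(g)+g(0)+\widehat g(0)$, induction on $k$ turns \eqref{Rogers} into
\[
2^k\,\E\prod_{i=1}^kS(g_i)=\sum_{U\text{ reduced}}I_U .
\]

\emph{Lines.} Let $U=\Q c$, with $c$ primitive and all $c_i\neq0$. Then $I_U=\int\prod g_i(c_iy)dy$. The $2^{k-1}$ lines with all $|c_i|=1$ contribute $2^k\int\prod g_i\,d\nu$. By H\"older's inequality $|I_U|\ll\prod|c_i|^{-n/k}$, so the others contribute $O(2^{-n/k})$. This proves \eqref{second}.

\emph{Hyperplanes, $k=3,4$.} Let $U=c^\perp$, with $c$ as before. Complete a basis of $U\cap \Z^k$ to a basis of $\Z^k$. This shows that $I_U$ is the density at the origin of the image of $\prod g_i(v_i)dv_i$ under the map $(v_i)\mapsto\sum c_iv_i$. By Fourier inversion, $I_U=\int\prod\widehat g_i(c_iy)dy$. So the hyperplanes contribute $2^k\int\prod\widehat g_i\,d\nu+O(2^{-n/k})$. This proves the case $k=3$.

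\emph{Planes in $\Q^4$.} Let $p_{ij}$ be the $2\times2$ minors of the basis matrix. They determine $U$, and satisfy
\[
p_{12}p_{34}-p_{13}p_{24}+p_{14}p_{23}=0 .
\]
Suppose first that no minor vanishes, and let $P$ be the largest absolute value of these three products. Then $P\geq2$ by parity, and all $|p_{ij}|\leq P$. Pair the four functions as in the largest product. The Cauchy--Schwarz inequality then gives $|I_U|\ll P^{-n/2}$. These planes contribute $\ll\sum_{P\geq2}P^{6-n/2}\ll2^{-n/2}$.

Suppose next that a minor vanishes, say $p_{12}=0$. After a change of basis the matrix is
\[
\begin{pmatrix}a_1&a_2&a_3&a_4\\0&0&b_3&b_4\end{pmatrix},
\]
and $q:=|a_1a_2b_3b_4|\neq0$ because $U$ is reduced. The integers $a_1,a_2,b_3,b_4,p_{34}$ determine all the minors, hence $U$. Parseval's formula in the variable $y_2$ gives
\[
I_U=\int_{\R^n}G_1(y)\,\widehat{G_2}(p_{34}y)\,dy,
\]
where $G_1(y)=g_1(a_1y)g_2(a_2y)$ and $G_2(y)=\widehat g_3(b_4y)\widehat g_4(b_3y)$. If $p_{34}\neq0$, then \eqref{Beckner} and the bounds on the $L^{8/3}$ norms give
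\[
|I_U|\ll\theta^n|p_{34}|^{-n/4}\|G_1\|_{4/3}\|G_2\|_{4/3}\ll\theta^n|p_{34}|^{-n/4}q^{-3n/8},
\]
and these terms sum to $O(\theta^n)$. If $p_{34}=0$, then $I_U=\int G_1\int G_2\ll q^{-n/2}$, and the terms with $q\geq2$ sum to $O(2^{-n/2})$. We are left with the four planes $\{z_1=\pm z_2,\ z_3=\pm z_4\}$, which contribute $2^4\int g_1g_2\,d\nu\int g_3g_4\,d\nu$.

The other two pairings of the indices behave in the same way. By \eqref{second}, these three products cancel, up to $O(2^{-n/2})$, when we pass from the fourth moment to the fourth cumulant.
\end{proof}

\subsection{A quadratic functional}
The distance from the Poisson process will be measured by
\[
Q(a):=\sum_{i\neq j}\langle u(v_i),u(v_j)\rangle\,a(x_i)a(x_j)
=\sum_\alpha S(au_\alpha)^2-S(a^2)-\int a^2d\nu .
\]
We show that $Q(a)$ is small unless $a^\dagger$ has substantial mass on a set of small volume. Define the norm
\begin{equation}\label{flat}
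\|g\|_\flat:=\sup_{\nu(\Omega)\leq n^2}\|g\one_\Omega\|_2\leq\min\big(\|g\|_2,\ n^{1/2}\|g\|_4\big).
\end{equation}

\begin{lem}\label{lem:Q}
Let $a\in L^1(\nu)\cap L^8(\nu)$ be radial and complex valued, and let $M=\|a\|_2+\|a\|_8$. Then
\[
\E|Q(a)|\ll \frac{M^2}n+M\|a^\dagger\|_\flat .
\]
\end{lem}

\begin{proof}
By polarization and homogeneity we may assume that $a$ is real and $M=1$. The set $\Omega=\{|a^\dagger|>1/n\}$ has $\nu(\Omega)\leq n^2$. Define the radial function $b$ by $b^\dagger=a^\dagger\one_{\Omega^c}$. Then
\[
\|b\|_2\leq1,\qquad \|b^\dagger\|_4^4\leq n^{-2},\qquad \|a-b\|_2\leq\|a^\dagger\|_\flat,\qquad \|a-b\|_4\ll n^{5/2}\theta^n .
\]
The last bound follows from \eqref{Beckner2}, because $\|a^\dagger\one_\Omega\|_{4/3}\leq n^{1/2}$. By \eqref{Beckner} we also have $\|\widehat{a^2}\|_4\ll\theta^n\|a\|_{8/3}^2\leq\theta^n$. In particular $\|bu_\alpha\|_*\ll1$ and $\|a^2\|_*\ll1$.

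Put $Y=\sum_\alpha S(bu_\alpha)^2$. By \eqref{second},
\[
\E\Big|\sum_\alpha S(au_\alpha)^2-Y\Big|\ll\sum_\alpha\|(a-b)u_\alpha\|_2\|(a+b)u_\alpha\|_2=\|a-b\|_2\|a+b\|_2\ll\|a^\dagger\|_\flat ,
\]
and $\E Y=\int a^2d\nu+O(\|a^\dagger\|_\flat+2^{-n/2})$. It therefore suffices to prove $\Var(Y-S(a^2))\ll n^{-2}$.

For centered random variables, $\Cov(\xi^2,\eta^2)=\kappa(\xi,\xi,\eta,\eta)+2(\E\xi\eta)^2$ and $\Cov(\xi^2,\eta)=\kappa(\xi,\xi,\eta)$. Since $\sum u_\alpha^2=1$, Lemma~\ref{lem:cumulants} yields
\begin{align*}
\Var Y&=\int b^4d\nu+\int (b^\dagger)^4d\nu+\frac2D\|b\|_2^4+O(n^4\theta^n),\\
\Cov(Y,S(a^2))&=\int a^2b^2d\nu+\int(b^\dagger)^2\,\widehat{a^2}\,d\nu+O(n^2\theta^n),\\
\Var S(a^2)&=\int a^4d\nu+O(\theta^n).
\end{align*}
The second integral in the middle line is at most $\|b^\dagger\|_{8/3}^2\|\widehat{a^2}\|_4\ll\theta^n$ in absolute value. Hence
\[
\Var(Y-S(a^2))=\int(a^2-b^2)^2d\nu+O(n^{-2})\ll\|a-b\|_4^2+n^{-2}\ll n^{-2}. \qedhere
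\]
\end{proof}

\section{A Poisson approximation at all volumes}

\subsection{The statement}
Write $\E_{\Pois}$ for the expectation when $\{x_j\}$ is replaced by the Poisson point process on $\R$ with intensity $\nu$. Campbell's formula \cite{Kingman} reads
\begin{equation}\label{Campbell}
\E_{\Pois}e^{iS(f)}=\exp\int\big(e^{if}-1-if\big)d\nu .
\end{equation}

\begin{thm}\label{thm:Poisson}
Let $\tau\in\R$, and let $\psi\in C_c^\infty(0,\infty)$ be complex valued with $\|\psi\|_{H^3}\leq C_0$. Suppose that $f=\re(\psi e_{i\tau})$ satisfies $|f|\leq1/2$. Then
\[
\left|\E e^{iS(f)}-\E_{\Pois}e^{iS(f)}\right|\ll_{C_0}\frac1n+\Big(\int_{-\infty}^{7\log n}|\psi^*(x)|^2dx\Big)^{1/2},
\]
where $\psi^*$ is given by \eqref{psi star}.
\end{thm}

The implied constant depends neither on $\tau$ nor on the support of $\psi$. The last term measures the weight that $S_L(f)=S_{L^*}(\widehat f)$ gives to short vectors of the dual lattice.

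\subsection{An interpolation}
For $r>0$ let
\[
P_rk(x)=\int_\R k(x+z)p_r(z)dz,\qquad p_r(z)=\frac{e^{-(z-r)^2/4r}}{\sqrt{4\pi r}} .
\]
This is the Markov semigroup with generator $k\mapsto k''+k'$, and it preserves $\int k\,d\nu$. We have $\|k(\cdot+z)\|_p=e^{-z/p}\|k\|_p$. Integrating this against $p_r$ and $|p_r''|$ gives, for $1<p<\infty$ and $c_p=1/p-1/p^2>0$,
\begin{equation}\label{decay}
\|P_rk\|_p\leq e^{-c_pr}\|k\|_p,\qquad \|P_rk''\|_p\ll\Big(1+\frac1r\Big)e^{-c_pr}\|k\|_p .
\end{equation}
The Fourier transform of the radial function $k(\cdot+z)$ is $e^{-z}\widehat k(\cdot-z)$, and $e^{-z}p_r(z)=p_r(-z)$. Hence $P_r$ commutes with the Fourier transform.

\begin{prop}\label{prop:interpolation}
Let $f\in C_c^\infty(\R)$ be real, with $|f|\leq1/2$. Put $h=e^{if}-1$, $h_r=P_rh$ and $a_r=h_r'/(1+h_r)$. Then
\[
\left|\E e^{iS(f)}-\E_{\Pois}e^{iS(f)}\right|\leq\int_0^\infty\E|Q(a_r)|\,dr .
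\]
\end{prop}

\begin{proof}
By convexity, $|h_r|\leq1/2$ and $|1+h_r|\leq1$. Put $g_r=\log(1+h_r)$, so that $g_r'=a_r$, and
\[
\Phi_r(L):=\prod_j\big(1+h_r(x_j)\big)=\exp\sum_jg_r(x_j).
\]
Then $|\Phi_r|\leq1$. The function $g_r$ and its derivatives decay faster than any exponential in $|x|$, locally uniformly in $r\geq0$. So we may differentiate term by term, and by \eqref{second} all the expressions below are integrable in $L$, locally uniformly in $r$.

From $\frac d{dr}g_r=g_r''+g_r'+a_r^2$ we get
\[
\frac{d\Phi_r}{dr}=\Phi_r\sum_j(g_r''+g_r'+a_r^2)(x_j).
\]
Now let the flows $e^{\epsilon A_\alpha}$ act on $L$, and set $\Delta=\frac1{n(n-1)}\sum_\alpha\partial_\alpha^2$. By \eqref{derivatives},
\[
\Delta\Phi_r=\Phi_r\Big(\sum_j(g_r''+g_r')(x_j)+\sum_{i,j}\langle u(v_i),u(v_j)\rangle a_r(x_i)a_r(x_j)\Big)
=\frac{d\Phi_r}{dr}+\Phi_rQ(a_r).
\]
Each flow preserves the distribution of $L$. Taking expectations in
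\[
(\partial_\alpha\Phi_r)(e^{A_\alpha}L)-(\partial_\alpha\Phi_r)(L)=\int_0^1(\partial_\alpha^2\Phi_r)(e^{\epsilon A_\alpha}L)\,d\epsilon
\]
therefore shows that $\E\Delta\Phi_r=0$. It follows that $|\frac d{dr}\E\Phi_r|\leq\E|Q(a_r)|$.

At one endpoint, $\Phi_0=\exp(i\sum f(x_j))$. For the other, write
\[
\sum_jg_r(x_j)=\int h\,d\nu+S(h_r)+O\Big(\sum_j|h_r(x_j)|^2\Big).
\]
As $r\to\infty$ we have $\|h_r\|_2\to0$, so the last two terms tend to zero in probability. By bounded convergence, $\E\Phi_r\to\exp\int h\,d\nu$. Multiplying by $\exp(-i\int f\,d\nu)$ and comparing with \eqref{Campbell} gives the result.
\end{proof}

To estimate the integral over $r$ we use the notation
\[
[k]_p:=\Big(\int_0^\infty\|P_rk'\|_p^2\,dr\Big)^{1/2}.
\]
For a radial Schwartz function $k$, integration by parts gives $\frac d{dr}\|P_rk\|_2^2=-2\|P_rk'\|_2^2$, so that
\begin{equation}\label{energy}
[k]_2^2=\tfrac12\|k\|_2^2 .
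\end{equation}
For other exponents, uniformity in $\tau$ comes from the next lemma. Oscillation at frequency $\tau$ makes the derivative large, but is smoothed out by time $\tau^{-2}$.

\begin{lem}\label{lem:two scale}
Let $k(x)=H(x,\tau x)$, where $H(x,\vartheta)$ is smooth and $2\pi$-periodic in $\vartheta$. Suppose that $H$ and its partial derivatives of order at most two are bounded in absolute value by $W(x)$. Then $[k]_p\ll_p\|W\|_p$ for $1<p<\infty$.
\end{lem}

\begin{proof}
If $|\tau|\leq1$, then $|k'|\leq2W$ and we apply \eqref{decay}. Otherwise let $\overline H(x)$ be the mean of $H$ in $\vartheta$, and set
\[
J(x,\vartheta)=\int_0^\vartheta\big(H(x,\vartheta_1)-\overline H(x)\big)d\vartheta_1,\qquad q(x)=\frac{J(x,\tau x)}\tau .
\]
As $J$ is periodic in $\vartheta$, we have $|q|\ll W/|\tau|$. Both $q''$ and $k'$ equal $\tau H_\vartheta(x,\tau x)+O(W)$. Thus $|q''|\ll|\tau|W$ and $|k'-q''|\ll W$, and \eqref{decay} gives
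\[
\|P_rk'\|_p\ll e^{-c_pr}\Big(1+\min\Big(|\tau|,\frac1{r|\tau|}\Big)\Big)\|W\|_p .
\]
The square of the minimum has integral $2$ over $0<r<\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Poisson}}
Implied constants may now depend on $C_0$. Let $W=e^{-x/2}(|\psi|+|\psi'|+|\psi''|)$. Then $\|W\|_2\ll1$. By Sobolev's inequality and the condition on the support, also $\|W\|_\infty\ll1$. Lemma~\ref{lem:two scale} applies to $h$ with majorant $O(W)$, and to $h-if$ with majorant $O(W^2)$. Hence
\begin{equation}\label{h bounds}
[h]_2+[h]_4+[h]_8+[h-if]_{4/3}\ll1 .
\end{equation}
Since $|a_r|\leq2|h_r'|$, this gives $\int_0^\infty(\|a_r\|_2+\|a_r\|_8)^2dr\ll1$. By Proposition~\ref{prop:interpolation}, Lemma~\ref{lem:Q} and the Cauchy--Schwarz inequality, the theorem is reduced to the bound
\begin{equation}\label{goal}
\int_0^\infty\|a_r^\dagger\|_\flat^2\,dr\ll\frac1{n^2}+\int_{-\infty}^{7\log n}|\psi^*|^2dx .
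\end{equation}

We separate the part of $a_r$ which is linear in $f$:
\[
a_r=iP_rf'+b_r,\qquad b_r=P_r(h-if)'-\frac{h_rh_r'}{1+h_r} .
\]
We have $\|b_r\|_{4/3}\leq\|P_r(h-if)'\|_{4/3}+2\|h\|_2\|h_r'\|_4$, so $\int\|b_r\|_{4/3}^2dr\ll1$ by \eqref{h bounds}. By \eqref{flat} and \eqref{Beckner2}, the contribution of $b_r$ to \eqref{goal} is $O(n^5\theta^{2n})$.

For the linear part, \eqref{dagger derivative} gives $(P_rf')^\dagger=-P_r(\widehat f\,)'$, and $\widehat f=\re(\psi^*e_{-i\tau})$. Use a smooth partition of unity with bounded derivatives to write $\widehat f=k_1+k_2$, with $k_1$ supported in $x\leq7\log n$ and $k_2$ in $x\geq6\log n$. By \eqref{flat} and \eqref{energy},
\[
\int_0^\infty\|P_rk_1'\|_\flat^2\,dr\leq\|k_1\|_2^2\leq\int_{-\infty}^{7\log n}|\psi^*|^2dx .
\]
Since $\|\psi^*\|_{H^3}\leq C_0$, the function $\psi^*$ and its first two derivatives are $O(1)$. So Lemma~\ref{lem:two scale} applies to $k_2$ with majorant $O(e^{-x/2}\one_{x\geq6\log n})$, whose $L^4(\nu)$ norm is $O(n^{-3/2})$. Therefore
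\[
\int_0^\infty\|P_rk_2'\|_\flat^2\,dr\leq n\,[k_2]_4^2\ll n^{-2}.
\]
This proves \eqref{goal}. \qed

\section{Reduction to the Poisson model}

From now on $\tau=\tau_n$ and $\lambda=\lambda_n$ are as in Theorem~\ref{thm:main}, and $\Lambda=\Lambda_n(\tau_n)$. Since $\Lambda\gg n$ and $\lambda\to\infty$, integrating \eqref{Stirling} gives
\begin{equation}\label{gamma ratio}
\gamma\Big(i\tau+\frac w\lambda\Big)=\gamma(i\tau)\exp\Big(-\frac\Lambda\lambda\big(w+o(1)\big)\Big),
\end{equation}
uniformly for $w$ in bounded subsets of $\C$.

\subsection{An expansion of the zeta function}
We first write $Z_L$ as one linear statistic, plus two terms involving essentially only the shortest vectors of $L$ and $L^*$. This is a variant of the approximate functional equation. Let $G(z)=e^{z^2/2}$, and for $|\re\delta|<1/2$ put
\begin{align*}
\chi(x)&=\frac1{2\pi i}\int_{(1)}G(z)e^{-zx}\frac{dz}z=\frac1{\sqrt{2\pi}}\int_x^\infty e^{-y^2/2}dy,\\
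k_\delta(x)&=\frac1{2\pi i}\int_{(0)}G(\delta-\zeta)\,\frac{1-\gamma(\delta)/\gamma(\zeta)}{\delta-\zeta}\,e_\zeta(x)\,d\zeta ,
\end{align*}
where $(c)$ is the vertical line with real part $c$. The last integrand is holomorphic in $\re\zeta>-1/2$. Shifting the contour in both directions shows that $k_\delta\in L^1(\nu)\cap L^2(\nu)$.

\begin{lem}\label{lem:expansion}
For $|\re\delta|<1/2$ and every $L$,
\[
Z_L(\delta)=S_L(k_\delta)+S_L(\chi e_\delta)+\gamma(\delta)S_{L^*}(\chi e_{-\delta}).
\]
\end{lem}

\begin{proof}
Suppose that $g=\frac1{2\pi i}\int_{(c)}\tilde g(\zeta)e_\zeta\,d\zeta$, where $c<1/2$ and $\tilde g$ is holomorphic and rapidly decreasing in $c\leq\re\zeta\leq1$. Then $\int g\,d\nu=\tilde g(1/2)$ by Fourier inversion. Move the contour to $\re\zeta=1$, sum over the $x_j$, and move it back across the pole of $Z_L$. The result is
\[
S_L(g)=\frac1{2\pi i}\int_{(c)}\tilde g(\zeta)Z_L(\zeta)\,d\zeta .
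\]
Choose $-1/2<c_-<\re\delta<c_+<1/2$. Then
\begin{align*}
S_L(\chi e_\delta)&=\frac1{2\pi i}\int_{(c_+)}\frac{G(\delta-\zeta)}{\zeta-\delta}Z_L(\zeta)\,d\zeta,\\
\gamma(\delta)S_{L^*}(\chi e_{-\delta})&=\frac1{2\pi i}\int_{(c_-)}\frac{G(\delta-\zeta)}{\delta-\zeta}\,\frac{\gamma(\delta)}{\gamma(\zeta)}Z_L(\zeta)\,d\zeta,\\
S_L(k_\delta)&=\frac1{2\pi i}\int_{(c_-)}\frac{G(\delta-\zeta)}{\delta-\zeta}\Big(1-\frac{\gamma(\delta)}{\gamma(\zeta)}\Big)Z_L(\zeta)\,d\zeta .
\end{align*}
In the second line we replaced $\zeta$ by $-\zeta$ and used \eqref{FE}. The sum of the three lines is the residue at $\zeta=\delta$ of the first integrand, which is $Z_L(\delta)$.
\end{proof}

For $\varphi\in L^2(\R)$ define
\[
\mathcal B_n(\varphi):=S_L\big(\lambda^{-1/2}\varphi(x/\lambda)\,e_{i\tau}(x)\big).
\]
By \eqref{second},
\begin{equation}\label{L2 bound}
\E|\mathcal B_n(\varphi)|^2\ll\int_\R|\varphi(y)|^2dy .
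\end{equation}

\begin{lem}\label{lem:reduction}
For $w\in\mathcal D_R$ let $\varphi_w(y)=e^{-wy}\one_{0<y<R}$. Then $\E|F_n(w)-\mathcal B_n(\varphi_w)|\to0$. Moreover, on each compact subset of $\mathcal D_R$, $\E|F_n(w)|$ is uniformly bounded for large $n$.
\end{lem}

\begin{proof}
Let $w$ lie in a fixed compact subset of $\mathcal D_R$, and let $\delta=i\tau+w/\lambda$. For large $n$ we have $|\re\delta|\leq1/4$, and $|\gamma(\delta)|\ll1$ by \eqref{gamma ratio}. Also
\[
\|\chi e_{\pm\delta}\|_1\leq\int_\R\chi(x)e^{x/2+|x|/4}dx\ll1 .
\]
By Siegel's theorem, the last two terms of Lemma~\ref{lem:expansion} contribute $O(\lambda^{-1/2})$ to $F_n(w)$ in mean.

In the integral for $k_\delta$, substitute $\zeta=i\tau+i\xi/\lambda$. We find $\lambda^{-1/2}S_L(k_\delta)=\mathcal B_n(\varphi_{n,w})$, where
\[
\varphi_{n,w}(y)=\frac1{2\pi}\int_\R m_n(\xi)e^{-i\xi y}d\xi,\qquad
m_n(\xi)=G\Big(\frac{w-i\xi}\lambda\Big)\frac{1-\gamma(\delta)/\gamma(i\tau+i\xi/\lambda)}{w-i\xi}.
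\]
The factor $G$ and the numerator are bounded. If $R=\infty$, the denominator is bounded away from zero. If $R<\infty$ and $|w-i\xi|\leq1$, the numerator is $O(|w-i\xi|)$ by \eqref{Stirling}. In both cases $|m_n(\xi)|\ll1/(1+|\xi|)$. By \eqref{gamma ratio}, for each $\xi$,
\[
m_n(\xi)\to\frac{1-e^{-R(w-i\xi)}}{w-i\xi}=\int_\R\varphi_w(y)e^{i\xi y}dy ,
\]
where the exponential in the numerator is read as $0$ if $R=\infty$. By dominated convergence and Plancherel's theorem, $\varphi_{n,w}\to\varphi_w$ in $L^2(\R)$, with norms bounded uniformly in $w$. Both claims now follow from \eqref{L2 bound}.
\end{proof}

\subsection{Computing in the Poisson model}
It remains to see that $\mathcal B_n$ tends to white noise.

\begin{prop}\label{prop:white noise}
For $\varphi_1,\dots,\varphi_k\in L^2(0,R)$, the vector $(\mathcal B_n(\varphi_j))_{j\leq k}$ converges in distribution to $(\int_0^R\varphi_j\,dB)_{j\leq k}$.
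\end{prop}

\begin{proof}
By linearity and L\'evy's continuity theorem, we need to show that
\begin{equation}\label{char fn}
\E\exp\big(i\re\mathcal B_n(\varphi)\big)\to e^{-\sigma^2/2},\qquad \sigma^2=\Var\Big(\re\int_0^R\varphi\,dB\Big),
\end{equation}
for each $\varphi\in L^2(0,R)$. Here $\sigma^2=\int(\re\varphi)^2$ in case (a), and $\sigma^2=\frac12\int|\varphi|^2$ in case (b). By \eqref{L2 bound} we may assume $\varphi\in C_c^\infty(0,R)$. Put $\psi(x)=\lambda^{-1/2}\varphi(x/\lambda)$ and $f=\re(\psi e_{i\tau})$. Then $\re\mathcal B_n(\varphi)=S(f)$, the norm $\|\psi\|_{H^3}$ is bounded, and $\|f\|_\infty\to0$. So Theorem~\ref{thm:Poisson} applies, and we check that its error term tends to zero.

Suppose $R<\infty$, and write $\varphi(y)=\int\tilde\varphi(\xi)e^{-i\xi y}d\xi$. By \eqref{psi star}, \eqref{gamma ratio} and dominated convergence,
\[
\frac{\lambda^{1/2}\psi^*(\lambda y)}{\gamma(i\tau)}=\int_\R\tilde\varphi(\xi)\frac{\gamma(i\tau+i\xi/\lambda)}{\gamma(i\tau)}e^{i\xi y}d\xi\longrightarrow\varphi(R-y)
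\]
in $L^2(\R)$. The limit is supported in $y>0$, and $(\log n)/\lambda\to0$ because $\lambda\asymp\Lambda\gg n$. Hence $\int_{-\infty}^{7\log n}|\psi^*|^2dx\to0$.

Suppose $R=\infty$. We differentiate $\tilde\psi(\eta)\gamma(i\tau+i\eta)e^{i\Lambda\eta}$ in $\eta$, and use \eqref{Stirling} and Plancherel's theorem. With norms taken in $L^2(\R,dx)$, this gives
\[
\|(x-\Lambda)\psi^*\|\ll\|x\psi\|+n\|\psi'\|+\|\psi\|\log n\ll\lambda+\frac n\lambda+\log n=o(\Lambda).
\]
Since $|x-\Lambda|\geq\Lambda/2$ for $x\leq7\log n$, we reach the same conclusion.

We may therefore replace $\E$ by $\E_{\Pois}$ in \eqref{char fn}, and finish as in \cite{RW}. By \eqref{Campbell}, the cumulants of $S(f)$ in the Poisson model are $\kappa_m=\int f^md\nu$ for $m\geq2$. We have
\[
\kappa_2=\int_0^R\big(\re(\varphi(y)e^{-i\tau\lambda y})\big)^2dy\to\sigma^2,
\]
using the Riemann--Lebesgue lemma in case (b). For $m\geq3$ we have $|\kappa_m|\leq\|f\|_\infty^{m-2}\kappa_2$. Thus
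\[
\E_{\Pois}e^{iS(f)}=\exp\sum_{m\geq2}\frac{i^m\kappa_m}{m!}\to e^{-\sigma^2/2}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:values}]
By Lemma~\ref{lem:reduction} and Proposition~\ref{prop:white noise}, the finite dimensional distributions of $F_n$ converge to those of $F$. Let $K\subset\mathcal D_R$ be compact. For large $n$, $F_n$ is holomorphic on a fixed neighbourhood of $K$. The mean value inequality and the second part of Lemma~\ref{lem:reduction} give $\E\sup_K|F_n|\ll_K1$. As $K$ is arbitrary, Montel's theorem gives tightness, and Theorem~\ref{thm:main} follows.

For Theorem~\ref{thm:values}, take $t_n=0$ or $|t_n|\to\infty$, and set $\tau_n=2t_n/n$ and $\lambda_n=\Lambda_n(\tau_n)$. Then $R=1$ and $\lambda_n|\tau_n|\gg|t_n|$, so
\[
F_n(0)=\Big(\frac{\omega_n}2\Big)^{-i\tau_n}\frac{E_n(L,n/4+it_n)}{\sqrt{2\omega_n\Lambda_n(\tau_n)}}
\]
converges in distribution to $B(1)$. In the complex case the unimodular factor can be dropped, since the limit is rotation invariant.
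\end{proof}

\subsection{The zeros}
We now prove Corollary~\ref{cor:zeros}. By Hurwitz's theorem, the map from a holomorphic function to the counting measure of its zeros is continuous, for the vague topology, at every function which is not identically zero. Almost surely $F$ is such a function, so i) follows from the continuous mapping theorem.

For ii), take $R=1$ and $B$ complex. With $x=\re w$, we have $\E|F(w)|^2=e^{-x}\sinh(x)/x$. By the Edelman--Kostlan formula \cite[\S2.4]{HKPV}, the intensity of the zeros of $F$ is $1/(4\pi)$ times the Laplacian of $\log\E|F|^2$. It therefore equals $p(x)/(2\pi)$, where
\[
p(x)=\frac12\Big(\frac1{x^2}-\frac1{\sinh^2x}\Big)=\frac12\Big(\coth x-\frac1x\Big)'
\]
is a probability density. It suffices to show that for bounded open sets $I$,
\begin{equation}\label{lower bound}
\liminf_{n\to\infty}\liminf_{T\to\infty}\E\Pi_{L,T}(I)\geq\int_Ip(x)dx ,
\end{equation}
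since we can then exhaust the interior of an interval, and the interior of its complement, by such sets.

Let $N_t$ be the number of zeros of $w\mapsto E_n(L,\frac n4+it+\frac w{2\log T})$ in the region $\re w\in I$, $0<\im w<1$, and let $N$ be the number of zeros of $F$ there. A given zero of $E_n$ is counted by $N_t$ for a set of $t$ of measure at most $1/(2\log T)$. For each fixed $L$, the Riemann--von Mangoldt formula (see \cite{Steuding}) says that the number of zeros with $T<\im\rho\leq2T$ is asymptotic to $\pi^{-1}T\log T$. Hence for any fixed $M$,
\[
\Pi_{L,T}(I)\geq\frac{2\pi}T\int_T^{2T-1}\min(N_t,M)\,dt-\epsilon_L(T),
\]
where $0\leq\epsilon_L(T)\leq2\pi M$ and $\epsilon_L(T)\to0$ as $T\to\infty$. By bounded convergence, $\E\epsilon_L(T)\to0$ for each $n$.

Now let $T=T_n\geq e^n$ and $t_n\in[T_n,2T_n]$ be arbitrary. Part i) applies with $\tau_n=2t_n/n$, $\lambda_n=n\log T_n$ and $R=1$. Since the region is open, it gives $\liminf_n\E\min(N_{t_n},M)\geq\E\min(N,M)$. So the left side of \eqref{lower bound} is at least $2\pi\E\min(N,M)$. As $M\to\infty$ this tends to $2\pi\E N=\int_Ip$, which establishes \eqref{lower bound} and with it Corollary~\ref{cor:zeros}. \qed

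\end{document}
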